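\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Local rigidity of parabolic actions in rank one]
{Cohomological equation and local rigidity of parabolic actions in rank one}
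\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be $\Sp(n,1)$, $n\geq2$, or $F_4^{-20}$, let $\Gamma$ be a cocompact lattice in $G$, and let $N$ be a horospherical subgroup. We prove that the parabolic actions of $N$, and of every lattice in $N$, on $G/\Gamma$ are $C^\infty$ locally rigid. For the other simple Lie groups of real rank one, we show that local rigidity fails whenever $\Gamma$ has positive first Betti number. Thus, in rank one, these actions are locally rigid on all compact quotients exactly when $G$ has property (T).

The higher rank trick, on which earlier rigidity theorems for parabolic actions on semisimple quotients rest, is not available in rank one. We replace it by a maximum principle that combines commuting vectors in the complexified Lie algebra with a rate of mixing. No tame estimate for the cohomological equation is needed.
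\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The problem of conjugating a perturbed group action back to the original one linearizes to a cohomological equation. For algebraic actions of higher rank abelian groups with some hyperbolicity, both problems are well understood, and local rigidity is the rule; see \cite{KS}, \cite{DK1} and \cite{VW}.

A parabolic action has no invariant structure that is known to survive a perturbation, so one has to solve the linear problem by representation theory and then iterate. Flaminio and Forni \cite{FF} solved the cohomological equation of the horocycle flow and found infinitely many obstructions. Mieczkowski \cite{Mie} and Ram\'irez \cite{Ra} showed that the obstructions disappear for suitable abelian unipotent actions in higher rank, and Damjanovi\'c and Katok \cite{DK2} obtained a transversal form of local rigidity in a model case. The closest result to ours is due to Wang \cite{Wa}. She proved local rigidity for a class of unipotent $\R^k$ actions, including those of abelian subgroups of maximal dimension in $\SL(n,\R)$, $n\geq6$.

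Discrete actions are harder. Tanis and Wang \cite{TW}, \cite{TW2} showed that the solution of the cohomological equation of a horocycle map loses half of its derivatives, which is too much for the usual KAM scheme. They proved tame cocycle rigidity for discrete actions in higher rank, as a step toward local rigidity. Rigidity theorems for discrete parabolic actions have since been obtained on Heisenberg nilmanifolds \cite{DT} and on tori \cite{DFS}.

On semisimple quotients, all of these rigidity results use higher rank in the same way. A solution is smooth along the centralizer of any element of the action, and these centralizers generate the ambient group. In rank one, the centralizers of all nontrivial elements of a unipotent subgroup lie in one parabolic subgroup, and the argument says nothing about the transverse directions. The rigidity theorems that we know for solvable subgroups of rank one groups, such as \cite{As}, \cite{Ma2} and \cite{Ok}, concern subgroups that contain a hyperbolic element.

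\smallskip

In this paper we prove that horospherical actions, both discrete and continuous, are nevertheless locally rigid on all compact quotients of the rank one groups with property (T); see Theorem~\ref{thm:main}. To our knowledge, these are the first locally rigid parabolic actions on quotients of a rank one group. Property (T) cannot be omitted; see Theorem~\ref{thm:flex}.

The main point is the regularity of solutions along the opposite horospherical subgroup. Two facts are used. First, there are nonzero commuting vectors $Y$ and $Z$ in the \emph{complexified} opposite and horospherical Lie algebras. Hence the derivatives $Y^kh$ of a solution satisfy an overdetermined first order system along the orbits. Second, the geodesic flow mixes at a rate $e^{-\kappa s}$ with $\kappa>1$, so this system has a left inverse. For each $k$ we conclude that the Littlewood--Paley pieces of $h$ cannot decay with an exponent in a certain interval $(k-1-\beta,k)$, where $\beta>0$. These intervals overlap, and a maximum principle forces rapid decay.

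Several ingredients are adapted from earlier work. Smoothing in selected directions only was introduced into this problem by Wang \cite{Wa}. The patching of overlapping intervals is in the spirit of Wolff's interpolation theorem \cite{Wo}. The iteration follows Moser's method as developed in \cite{Ze} and \cite{DK1}, but we run it with two frequency cutoffs of very different sizes.

\subsection{Results}

Let $G$ be a connected simple Lie group of real rank one with finite center, let $\Gamma\subset G$ be a cocompact lattice, and let $M=G/\Gamma$. Fix $X\in\g$ such that
\[
\g=\g_{-2}\oplus\g_{-1}\oplus\g_0\oplus\g_1\oplus\g_2,\qquad \ad X=j\text{ on }\g_j,\qquad \g_1\neq0,
\]
and put $a_s=\exp(sX)$. Let $N$, $N^-$ and $G_0$ be the connected subgroups with Lie algebras $\n=\g_1\oplus\g_2$, $\n^-=\g_{-1}\oplus\g_{-2}$ and $\g_0$. Let $P=G_0N$ and $P^-=G_0N^-$.

Throughout, $\Delta$ denotes either $N$ or a lattice in $N$. Its \emph{standard action} on $M$ is the action by left translations.

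\subsubsection{Local rigidity}

Two actions of a lattice are $C^r$ close if they are $C^r$ close on a fixed finite generating set. Two actions of $N$ are $C^r$ close if their generating vector fields are. The standard action is \emph{locally rigid} if, for some $r$, every $C^\infty$ action sufficiently $C^r$ close to it is $C^\infty$ conjugate to an action by left translations.

A linear map $D:\g_1\to\g_2$, applied to the $\g_1$ component of $\log\gamma$, defines a homomorphism $D:N\to\g_2$. Then
\[
\iota_D(\gamma)=\gamma\exp D(\gamma)
\]
is an automorphism of $N$ that fixes $\exp\g_2$ pointwise.

\begin{theorem}\label{thm:main}
Let $G$ be locally isomorphic to $\Sp(n,1)$, $n\geq2$, or to $F_4^{-20}$. There is an integer $r$ such that the following holds. For every $C^\infty$ action $\alpha$ of $\Delta$ on $M$ that is sufficiently $C^r$ close to the standard action, there are a $C^\infty$ diffeomorphism $H$ of $M$ and $D\in\Hom(\g_1,\g_2)$ such that
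\[
\alpha(\gamma)(H(x))=H(\iota_D(\gamma)x)\qquad\text{for all }\gamma\in\Delta,\ x\in M.
\]
As $\alpha$ tends to the standard action in $C^r$, we can arrange that $D\to0$ and $H\to\mathrm{id}$ in $C^2$.
\end{theorem}

The perturbation is not assumed to preserve a volume or the horospherical foliation.

\begin{theorem}\label{thm:flex}
Let $G$ be locally isomorphic to $\SO(n,1)$ or $\SU(n,1)$, and suppose that $\Hom(\Gamma,\R)\neq0$. Then the standard action of $\Delta$ is a $C^\infty$ limit of smooth actions that are not $C^1$ conjugate to any action by left translations.
\end{theorem}

Such lattices exist in all of these groups, by Millson \cite{Mil} and Kazhdan \cite{Ka}. The groups in Theorem~\ref{thm:main} are exactly the rank one groups with property (T) \cite{Ko2}. Hence we have the following.

\begin{corollary}
The standard action of $\Delta$ on $G/\Gamma$ is locally rigid for every cocompact lattice $\Gamma$ if and only if $G$ has property \textup{(T)}.
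\end{corollary}

We do not decide what happens for lattices in $\SO(n,1)$ and $\SU(n,1)$ with vanishing first Betti number.

\subsubsection{The cohomological equation}\label{sec:coh}

From now on, except in Section~\ref{sec:flex}, $G$ is as in Theorem~\ref{thm:main}. Let $\pi$ be the regular representation on the space $\cH$ of functions in $L^2(M)$ with zero mean.

Fix a lattice $\Lambda\subset N$ and a basis $\lambda_1,\dots,\lambda_d$ of $\Lambda\cap\exp\g_2$, where $d=\dim\g_2\in\{3,7\}$. Fix a finite symmetric generating set $S\subset\Lambda\setminus\{e\}$ containing this basis. For $|D|\leq1$ write
\[
\delta_\gamma=\pi(\iota_D(\gamma))-1,\qquad \delta_j=\delta_{\lambda_j}.
\]
For a family $f=(f_\gamma)_{\gamma\in S}$ put $(\partial f)_{j,\gamma}=\delta_jf_\gamma-\delta_\gamma f_{\lambda_j}$. This vanishes when $f$ is a cocycle. The norm of a family is the maximum of the norms of its members.

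Fix a basis of each $\g_j$. For $1\leq T\leq t$, form the \emph{scaled basis} of $\g$ by multiplying the basis vectors of $\p$, $\g_{-1}$ and $\g_{-2}$ by $T^{-1}$, $t^{-1}$ and $t^{-2}$, respectively. Let
\[
|F|_{r;T,t}=\max\norm{B_1\cdots B_iF}_{C^0},
\]
where $0\leq i\leq r$ and $B_1,\dots,B_i$ run over the scaled basis. These norms do not increase with $T$ or $t$. For $\gamma$ in a compact subset of $N$, the matrix of $\Ad\gamma$ in the scaled basis is bounded uniformly in $T$ and $t$. So translation by $\gamma$ is uniformly bounded for these norms.

The next theorem says that an almost cocycle is close to the coboundary of a function whose frequencies are only slightly larger.

\begin{theorem}\label{thm:linear}
There is a constant $c$ with the following property. For all $\ell\geq1$ and $\eta\in(0,1]$ there is $W_0$, and for every $W\geq W_0$ there is an integer $r_0$, such that the following holds. Let $t\geq2$, $T=t^{1/W}$, $t^{-\ell}\leq\mu\leq1$ and $|D|\leq1$. Let $f$ be a family of smooth real functions of zero mean with
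\[
\norm{f}_{C^0}\leq1,\qquad\norm{\partial f}_{C^0}\leq\mu,\qquad|f|_{r_0;T,t}\leq At^\ell.
\]
Then there is a smooth real function $h$ of zero mean such that, for all $\gamma\in S$ and $r\geq0$,
\[
\norm{f_\gamma-\delta_\gamma h}_{C^0}\leq C_0t^c\mu^{1/3},\qquad
|h|_{r;T^{1+\eta},t^{1+\eta}}\leq C_rt^c.
\]
The constant $C_r$ depends only on $r,\ell,\eta,W$ and $A$.
\end{theorem}

\begin{theorem}\label{thm:cocycle}
Every smooth real valued cocycle over the standard action of $\Delta$ is smoothly cohomologous to a homomorphism $\Delta\to\R$.
\end{theorem}

By a theorem of Maruhashi \cite{Ma1}, it follows that the standard action of $N$ is parameter rigid: every smooth locally free action of $N$ with the same orbits is smoothly conjugate to it, up to an automorphism of $N$.

\subsection{Sobolev norms and conventions}\label{sec:conv}

We write $\norm{\cdot}$ for the $L^2$ norm and $\norm{\cdot}_j$, $j\in\Z$, for the Sobolev norms on $M$. The norm $\norm{\cdot}_{P,p}$ uses derivatives of order at most $p$ along $P$ only, and similarly for other subgroups. The complexified enveloping algebra $U(\g)$ acts through $\pi$.

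In Sections~\ref{sec:linear} and~\ref{sec:kam}, the constants implied by $\lesssim$ may depend on $\ell,\eta,W,A$, on the orders of the norms and on the test functions involved. They never depend on $t$, $\mu$, $D$ or $f$. The letters $c$ and $b$ denote exponents that may change from line to line. The exponent $c$ depends only on $G$ and $\Lambda$. The exponent $b$ may also depend on $\ell$ and $\eta$, \emph{but not on $W$}. Hence we may choose $W_0$ so that each power $T^b$ that occurs is at most $t$. We write $O(t^{-\infty})$ for a quantity that is $\lesssim t^{-q}$ for every $q$.

Call $v\in\cH$ \emph{admissible} if there is $b$ such that $\norm{v}_{P,p}\lesssim t^bT^p$ for all $p$. In that case
\begin{equation}\label{eq:intP}
\norm{v}_{P,p}\lesssim T^{p+1}\norm{v}+O(t^{-\infty}).
\end{equation}
To see this, take $\varrho=T^{1+1/p}$ and $q$ large in the interpolation inequality $\norm{v}_{P,p}\lesssim\varrho^p\norm{v}+\varrho^{p-q}\norm{v}_{P,q}$. In the same way, if $\norm{v}_j\lesssim t^{b+4j}$ for all $j\geq0$, then
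\begin{equation}\label{eq:intG}
\norm{v}_j\lesssim t^{4j+9}\norm{v}_{-2}+O(t^{-\infty}).
\end{equation}

The facts about $G$ and its representations that we use are collected in Appendix~\ref{app}.

\section{Proof of Theorems~\ref{thm:linear} and \ref{thm:cocycle}}\label{sec:linear}

We may assume that $t$ is large, since for bounded $t$ we can take $h=0$. We argue as if $|f|_{r;T,t}\lesssim t^\ell$ held for all $r$. Only finitely many values of $r$, determined by $\ell,\eta$ and $W$, will be used, and this defines $r_0$.

After two preparatory subsections, we construct an approximate solution $h^0$ that is smooth along $P$. We then show that $h^0$ is close to its smoothing along $N^-$.

\subsection{Averages along $N$ and $N^-$}

On $N$ and on $N^-$, give the exponential coordinates in $\g_{\pm j}$ the degree $j$. Let $\cT_L$ be the space of complex test functions that are orthogonal to all polynomials of degree less than $L$. A \emph{mollifier of order $L$} is a real test function $\varphi$ with $\int\varphi q=q(e)$ for all such polynomials $q$.

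For a test function $\xi$ on either group and $s>0$, put
\[
\xi_s=\pi(a_{\log s})\pi(\xi)\pi(a_{\log s})^{-1}.
\]
On $N$ this is an average over distance $s$, and on $N^-$ it is an average over distance $1/s$. Convolution with elements of the enveloping algebra is defined by $\pi(\xi*u)=\pi(\xi)u$ and $\pi(u*\xi)=u\pi(\xi)$. We write $Y^J$ for a word of length $|J|$ in the basis of $\g_1$ or of $\g_{-1}$, according to the group.

\begin{lemma}\label{lem:moments}
A test function lies in $\cT_L$ if and only if it has the form $\sum_{|J|=L}\xi^J*Y^J$ with test functions $\xi^J$. The same holds with $Y^J*\xi^J$.
\end{lemma}

\begin{proof}
Such sums lie in $\cT_L$, because $Y^J$ lowers degrees by $|J|$. Conversely, fix $\varphi$ with integral one. A test function with integral zero is a divergence, and $\g_{\pm1}$ generates the Lie algebra. So every test function has the form $z\varphi+\sum_{|J|=1}\xi^J*Y^J$ with $z\in\C$. Iterating, we write $\xi\in\cT_L$ as $\varphi*u+\sum_{|J|=L}\xi^J*Y^J$, where $u$ has degree less than $L$. Then $\varphi*u\in\cT_L$. Pairing it with homogeneous polynomials of the lowest degree occurring in $u$ shows that $u=0$.
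\end{proof}

\begin{lemma}\label{lem:comm}
Let $\xi$ be a test function on $N^-$ and let $Z\in\g_j$, $j\geq0$. Then $[\xi_s,Z]$ is a finite sum of terms
\[
s^{-i}B\xi'_s\quad(1\leq i\leq j,\ B\in\g_{j-i})\qquad\text{and}\qquad s^{-j}\xi'_s,
\]
with test functions $\xi'$ independent of $s$. If $\xi$ lies in $\cT_L$ or is a mollifier of order $L$, then every $\xi'$ lies in $\cT_{L-j}$. The operators $\xi_s$, $s\geq1$, are uniformly bounded for each norm $\norm{\cdot}_{P,p}$.
\end{lemma}

\begin{proof}
We have $\pi(\xi)Z=\int\xi(y)(\Ad(y)Z)\pi(y)\,dy$. The component of $\Ad(y)Z$ in $\g_{j-i}$ is a homogeneous polynomial of degree $i$ in $y$. For $i>j$ we absorb this component into the test function, as a derivative of degree $i-j$. This proves the formula for $s=1$, and conjugation by $a_{\log s}$ gives the general case. The last assertion follows by induction.
\end{proof}

Let $\kappa>1$ and $c_0$ be as in Proposition~\ref{prop:mix}. Fix $\beta\in(0,1)$ with $\kappa(1-\beta)>1+\beta$. Let $\norm{v}_{(s)}$ be the largest norm of a derivative of $v$ of order at most $c_0$ along the basis vectors of $\g_0$, $s^{-1}\g_{-1}$ and $s^{-2}\g_{-2}$. Sums over $R$ are always over $R\in2^\Z$.

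\begin{lemma}\label{lem:K}
Let $\psi$ and $\xi$ be test functions on $N$ and $N^-$, respectively. For smooth $v\in\cH$ and $s>0$,
\begin{equation}\label{eq:K1}
\sum_RR\norm{\psi_Rv}\lesssim s\norm{v}_{(s)}.
\end{equation}
If $s'\geq s$ and $v=\frac1{s'}\sum_iY_iv_i$, where $(Y_i)$ is the basis of $\g_{-1}$, then
\begin{equation}\label{eq:K2}
\sum_RR\norm{\xi_s\psi_Rv}\lesssim s\Big(\frac s{s'}\Big)^\beta\Big(\norm{v}_{G_0,c_0}+\max_i\norm{v_i}_{G_0,1}\Big).
\end{equation}
\end{lemma}

\begin{proof}
After conjugating by $a_{\log s}$, we may assume $s=1$. Let $R\geq1$ and $a=a_{\log R}$. We have
\begin{align*}
\langle\psi_Rv,w\rangle&=\langle v,\pi(a)\,\pi(\psi)^*\pi(a^{-1})w\rangle,\\
\langle\xi_1\psi_Rv,w\rangle&=\langle\pi(a)\,\pi(\psi)\pi(a^{-1})v,\pi(\xi)^*w\rangle.
\end{align*}
The operators $\pi(\psi)$ and $\pi(\psi)^*$ are smoothing along $N$, the operator $\pi(\xi)^*$ is smoothing along $N^-$, and $a$ commutes with $G_0$. So Proposition~\ref{prop:mix} gives
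\[
\norm{\psi_Rv}\lesssim R^{-\kappa}\norm{v}_{(1)},\qquad
\norm{\xi_1\psi_Rv}\lesssim R^{-\kappa}\norm{v}_{G_0,c_0}.
\]
Since $\kappa>1$, the first bound implies \eqref{eq:K1}.

Let $Y\in\g_{-1}$. Computing as in Lemma~\ref{lem:comm}, we find
\[
\psi_RY=Y\psi_R+R\Big(\psi^0_R+\sum_j\psi^j_RB_j\Big)
\]
with $B_j\in\g_0$ and test functions $\psi^j$ on $N$. Hence for all $R>0$,
\[
\norm{\xi_1\psi_Rv}\lesssim\frac{1+R}{s'}\max_i\norm{v_i}_{G_0,1}.
\]
For $R\leq1$ we use this bound. For $R>1$ we take the weighted geometric mean of the two bounds, which gives the factor $(R/s')^\beta R^{-\kappa(1-\beta)}$. The resulting series converges by the choice of $\beta$.
\end{proof}

\subsection{Commuting vectors in the complexification}

The first lemma is a version for modules of Tanaka's finiteness criterion \cite{Ta}.

\begin{lemma}\label{lem:finite}
Let $\mathfrak h$ be $\n_\C$ or $\n^-_\C$, and let $Q$ be a finitely generated graded $U(\mathfrak h)$-module. Suppose that $Q$ has no nonzero homomorphism to a nontrivial one-dimensional module. Then $Q$ is finite dimensional.
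\end{lemma}

\begin{proof}
The ideal $\mathfrak z=[\mathfrak h,\mathfrak h]$ is central. By hypothesis, the module $Q/\mathfrak zQ$ over the polynomial ring $U(\mathfrak h/\mathfrak z)$ is supported at the origin, so it is finite dimensional. By the graded Nakayama lemma, $Q$ is finitely generated over the polynomial ring $U(\mathfrak z)$. Its fiber at a point $\zeta$ of the support is a nonzero finite dimensional $\mathfrak h$-module on which $\mathfrak z$ acts by the scalars $\zeta$. Commutators have trace zero, so $\zeta=0$. Thus $Q$ is finite dimensional.
\end{proof}

\begin{proposition}\label{prop:pairs}
For each $k\geq0$ there are an integer $L(k)$ and finitely many pairs $(Y_i,Z_i)\in\g_{-1}^\C\times\g_1^\C$ with the following properties.
\begin{enumerate}
\item Every $\xi\in\cT_{L(k)}(N^-)$ has the form $\sum_i\xi^i*Y_i^k$ with test functions $\xi^i$.
\item There are test functions $\psi^{ij}$ on $N$ such that, for all smooth $v\in\cH$,
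\begin{equation}\label{eq:inverse}
Y_i^kv=\sum_j\sum_RR\,\psi^{ij}_R\,Y_j^kZ_jv.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K_0$ be the maximal compact subgroup of $G_0$. By Lemma~\ref{lem:structure} there is a $K_0$-orbit $\mathcal C\subset\g_{-1}^\C\times\g_1^\C$ of commuting pairs whose two projections span $\g_{-1}^\C$ and $\g_1^\C$. Let $V\subset U(\n^-)$ be the span of the elements $Y^k$ with $(Y,Z)\in\mathcal C$. Choose finitely many $(Y_i,Z_i)\in\mathcal C$ such that the tensors $Z_i\otimes Y_i^k$ span the same space as all the $Z\otimes Y^k$. Then the $Y_i^k$ span $V$.

A character of $\n^-_\C$ that annihilates $V$ is trivial. By Lemma~\ref{lem:finite}, the module $U(\n^-)/U(\n^-)V$ is finite dimensional. So $U(\n^-)V$ contains all sufficiently long words $Y^J$, and (1) follows from Lemma~\ref{lem:moments}.

Let $Q$ be the quotient of $U(\n)\otimes V$ by the submodule generated by the $Z_i\otimes Y_i^k$. A homomorphism from $Q$ to a character $\sigma\neq0$ is given by a functional $w\in V^*$ with
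\[
\sigma(Z)\,w(Y^k)=0\qquad\text{for all }(Y,Z)\in\mathcal C.
\]
Both factors are real analytic on the connected manifold $\mathcal C$, and the first does not vanish identically. So $w=0$, and $Q$ is finite dimensional. By Lemma~\ref{lem:moments}, if $L(k)$ is large and $\psi\in\cT_{L(k)}(N)$, there are test functions $\psi^{ij}$ with
\[
\psi\otimes Y_i^k=\sum_j(\psi^{ij}*Z_j)\otimes Y_j^k.
\]
Apply $\pi$, use $[Y_j,Z_j]=0$, and conjugate by $a_{\log R}$. This gives
\[
\psi_RY_i^kv=R\sum_j\psi^{ij}_RY_j^kZ_jv.
\]
Finally, take a mollifier $\phi$ of order $L(k)$ on $N$, and define $\psi$ by $\psi_1=\phi_{1/2}-\phi_1$. The operators $\phi_R$ tend strongly to the identity as $R\to0$, and to zero as $R\to\infty$ by \eqref{eq:K1}. So the sum over $R$ telescopes to \eqref{eq:inverse}.
\end{proof}

The case $k=0$, together with \eqref{eq:K1}, shows that for smooth $v\in\cH$,
\begin{equation}\label{eq:poincare}
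\norm{v}\lesssim\max_{Z\in\g_1,\ |Z|=1}\norm{Zv}_{c_0}.
\end{equation}

\subsection{An approximate solution that is smooth along $P$}

\begin{proposition}\label{prop:h0}
There is a $P$-smooth vector $h^0\in\cH$ such that, for all $p\geq0$ and $\gamma\in S$,
\[
\norm{h^0}_{P,p}\lesssim t^{2\ell+1}T^p,\qquad
\norm{f_\gamma-\delta_\gamma h^0}\lesssim\nu:=t^c\mu^{1/3}.
\]
\end{proposition}

From now on $\nu$ is fixed. Since $\nu\geq t^{-\ell}$, it absorbs all terms $O(t^{-\infty})$.

We use the spectral decomposition of $\cH$ under $\exp\g_2$. Choose coordinates $\zeta\in\R^d$ on $\g_2^*$ in which $\delta_j$ is multiplication by $e^{i\zeta_j}-1$. The origin has spectral measure zero, by mixing. Functions of $\zeta$ commute with $N$, and $\g_0$ differentiates them along linear vector fields. For $\chi\in C_c^\infty((-1,1)^d)$ put
\[
\chi^\sharp(\zeta)=\sum_{\tau\in2\pi\Z^d\setminus\{0\}}\chi(\zeta-\tau).
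\]
The following lemma is a form of the estimate of \cite{TW} along the normalizer of the horocycle flow.

\begin{lemma}\label{lem:div}
For each such $\chi$ and each $j$ there is a linear operator $Q$ on the $P$-smooth vectors such that
\[
\norm{Qv}_{P,p}\lesssim\norm{v}_{P,p+1},\qquad Q\delta_j=\chi^\sharp(\zeta),\qquad Q\delta_i=\delta_iQ\quad(i\neq j).
\]
The spectral support of $Qv$ lies in the support of $\chi^\sharp$.
\end{lemma}

\begin{proof}
Fix $\tau\in2\pi\Z^d\setminus\{0\}$. The group $G_0$ is transitive on $\R^d\setminus\{0\}$. By Mackey's imprimitivity theorem, $\pi|_P$ is induced from a unitary representation $\sigma_\tau$ of the stabilizer $P_\tau$.

On the ball $|\zeta-\tau|\leq|\tau|/2$, choose a smooth section $g(\zeta)\in G_0$ with $g(\zeta)\tau=\zeta$. We take all these sections to be $G_0$-conjugates of a single one. The ball contains the box $\Omega_\tau=\tau+(-1,1)^d$. Over this box a vector $v$ becomes a function $F(x)$ of $x=\zeta-\tau$, with values in the space of $\sigma_\tau$.

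In this model, each element of $\p$ acts as a linear combination of the identity and the operators $|\tau|\partial_i$ and $d\sigma_\tau(B)$, $B\in\p_\tau$. Conversely, these operators are combinations of the identity and elements of $\p$. The coefficients are functions of $\zeta/|\tau|$ with derivatives bounded uniformly in $\tau$. So the part of $\norm{v}_{P,p}$ that comes from $\Omega_\tau$ is uniformly comparable to
\begin{equation}\label{eq:localnorm}
\max_{|I|+l\leq p}|\tau|^{|I|}\norm{\partial^IF}_{L^2(\Omega_\tau;W^l)},
\end{equation}
where $W^l$ is the Sobolev space of $\sigma_\tau$. Since $\g_2$ acts in $\sigma_\tau$ by the character $\tau$, we have $|\tau|\norm{\cdot}_{W^l}\lesssim\norm{\cdot}_{W^{l+1}}$. Hence multiplication by a fixed smooth function of $x$ is uniformly bounded for \eqref{eq:localnorm}.

Define $Qv$ to be zero outside the boxes, and on $\Omega_\tau$ by
\[
\chi(x)\,\frac{x_j}{e^{ix_j}-1}\int_0^1(\partial_jF)(x_1,\dots,\sigma x_j,\dots,x_d)\,d\sigma.
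\]
The stated identities are immediate. The substitution $x_j\mapsto\sigma x_j$ has norm at most $\sigma^{-1/2}$ on $L^2$ of the box, which is integrable in $\sigma$. So $Q$ loses one derivative in \eqref{eq:localnorm}. The boxes are disjoint, and we sum the squares over $\tau$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:h0}]
Fix $\chi$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-\frac12,\frac12]^d$. Put $\varrho=2\mu^{-2/3}$ and
\[
m_j(\zeta)=\big(1-\chi^\sharp(\zeta)-\chi(\varrho\zeta)\big)\frac{e^{-i\zeta_j}-1}{\sum_l|e^{i\zeta_l}-1|^2},\qquad
h^\flat=\sum_jm_j(\zeta)f_{\lambda_j}.
\]
The derivatives of $m_j$ of order $p$ along linear vector fields are $\lesssim\varrho(1+|\zeta|)^p$. So $\norm{h^\flat}_{P,p}\lesssim\varrho\norm{f}_{P,p}\lesssim t^{2\ell}T^p$. Moreover,
\[
(1-\chi^\sharp)f_\gamma-\delta_\gamma h^\flat=\chi(\varrho\zeta)f_\gamma+\sum_jm_j(\zeta)(\partial f)_{j,\gamma}.
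\]
The last sum has norm $\lesssim\varrho\mu$. For $z\in\g_2$ large, $\exp z$ has Cartan projection $a_s$ with $e^s\asymp|z|$. So \eqref{eq:decay} gives $|\langle\pi(\exp z)f_\gamma,f_\gamma\rangle|\lesssim|z|^{-1}\norm{f}_{c_0}^2$. Integrating against the Fourier transform of $\chi(\varrho\zeta)^2$ and using \eqref{eq:intG}, we get
\[
\norm{\chi(\varrho\zeta)f_\gamma}\lesssim\varrho^{-1/2}\norm{f}_{c_0}\lesssim\varrho^{-1/2}t^c.
\]
Hence $\norm{(1-\chi^\sharp)f_\gamma-\delta_\gamma h^\flat}\lesssim t^c\mu^{1/3}$.

Now choose cutoffs $\chi_1=1$ on the support of $\chi$, and $\chi_2=1$ on the support of $\chi_1$. For $j=1,2$, let $Q_j$ be the operator of Lemma~\ref{lem:div} for $\chi_j$ and $\delta_j$. Put
\[
h^\sharp=Q_1\chi^\sharp f_{\lambda_1},\qquad e_\gamma=\chi^\sharp f_\gamma-\delta_\gamma h^\sharp.
\]
Then $\norm{h^\sharp}_{P,p}\lesssim t^\ell T^{p+1}$. Since $Q_1$ commutes with $\delta_2$, we have $\delta_2h^\sharp=\chi^\sharp f_{\lambda_2}+Q_1\chi^\sharp(\partial f)_{2,\lambda_1}$. Therefore
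\[
\delta_2e_\gamma=\chi^\sharp(\partial f)_{2,\gamma}-\delta_\gamma Q_1\chi^\sharp(\partial f)_{2,\lambda_1}.
\]
As $e_\gamma=Q_2\delta_2e_\gamma$, formula \eqref{eq:intP} gives $\norm{e_\gamma}\lesssim\norm{\partial f}_{P,2}\lesssim T^3\mu$. Take $h^0=h^\flat+h^\sharp$.
\end{proof}

\subsection{From the lattice to $N$}

We next pass from the difference equation to a differential equation. We begin with a Hardy inequality.

\begin{lemma}\label{lem:hardy}
Let $\gamma\in S$ and $Z=\log\iota_D(\gamma)$. For every $P$-smooth vector $v$,
\[
\norm{Zv}\lesssim\norm{\delta_\gamma v}_{P,1}.
\]
\end{lemma}

\begin{proof}
There is $X'\in\p$, bounded uniformly in $D$, with $[X',Z]=Z$. If $Z\in\g_2$, take $X/2$. Otherwise $Z$ is $N$-conjugate to its $\g_1$ component by Lemma~\ref{lem:structure}, and we take the corresponding conjugate of $X$.

Let $U=\pi(\exp Z)$. Then $U^{-1}X'U=X'+Z$, so
\[
\langle Zv,w\rangle=\langle X'\delta_\gamma v,Uw\rangle+\langle X'v,\delta_\gamma w\rangle.
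\]
For $w=Zv$, the last term equals $\langle Zv,(X'+1)\delta_\gamma v\rangle$. Hence $\norm{Zv}\leq2\norm{X'\delta_\gamma v}+\norm{\delta_\gamma v}$.
\end{proof}

Fix an integer $m$ with $\eta(m-1)\geq3\ell+1$, and put
\[
\omega(s)=\nu+t^{2\ell+1}(t/s)^m.
\]

\begin{proposition}\label{prop:cont}
For $Z\in\n$, $\xi\in\cT_{3m}(N^-)$ and $s\geq1$,
\[
\norm{\xi_sZh^0}\lesssim T^b\omega(s).
\]
\end{proposition}

\begin{proof}
The vectors $\log\iota_D(\gamma)$, $\gamma\in S$, span $\n$, uniformly in $D$. So we may assume $Z=\log\iota_D(\gamma)$. Write $U_\sigma=\pi(\exp\sigma Z)$, with $\sigma$ in a bounded set, and $v_{j,\sigma}=U_\sigma Z^jh^0$. These vectors are admissible, and so are their images under the operators $\xi_s$.

For $\xi\in\cT_m$ and $j\leq m$ we have
\begin{equation}\label{eq:data}
\norm{\xi_s\delta_\gamma v_{j,\sigma}}\lesssim T^b\omega(s).
\end{equation}
Indeed, write $\delta_\gamma h^0=f_\gamma-(f_\gamma-\delta_\gamma h^0)$. By Lemma~\ref{lem:moments}, the first term contributes $\lesssim s^{-m}t^{m+\ell}T^j$. By \eqref{eq:intP}, the second contributes $\lesssim T^{j+1}\nu$.

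We claim that for $0\leq j\leq m$ and $\xi\in\cT_{m+2j}$,
\begin{equation}\label{eq:claim}
\norm{\xi_sv_{j,\sigma}}\lesssim T^b\big(\omega(s)+t^{2\ell+1}s^{-j}\big).
\end{equation}
This is clear for $j=0$. Assume it for $j$, and let $\xi\in\cT_{m+2j+2}$. By Lemma~\ref{lem:comm} and \eqref{eq:intP},
\[
\norm{[\xi_s,Z]v_{j,\sigma}}\lesssim T^b\big(\omega(s)+t^{2\ell+1}s^{-j-1}\big).
\]
We have
\[
\delta_\gamma\xi_sv_{j,\sigma}=\xi_s\delta_\gamma v_{j,\sigma}+\int_0^1U_{1-\sigma'}[Z,\xi_s]v_{j,\sigma+\sigma'}\,d\sigma'.
\]
By \eqref{eq:data}, this vector satisfies the same bound. So does $Z\xi_sv_{j,\sigma}$, by Lemma~\ref{lem:hardy} and \eqref{eq:intP}. Since $\xi_sv_{j+1,\sigma}=Z\xi_sv_{j,\sigma}+[\xi_s,Z]v_{j,\sigma}$, the claim follows.

Let $q(z)$ be the Taylor polynomial of degree $m-1$ of $\log z$ at $z=1$. The function $x-q(e^x)$ vanishes to order $m$ at $x=0$. By Taylor's formula there is a bounded function $\vartheta$ with $x=q(e^x)+x^m\int_0^m\vartheta(\sigma)e^{\sigma x}d\sigma$. Hence
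\[
Zh^0=q(U_1)h^0+\int_0^m\vartheta(\sigma)v_{m,\sigma}\,d\sigma.
\]
Since $q(1)=0$, the first term is a linear combination of vectors $\delta_\gamma v_{0,\sigma}$. We conclude by \eqref{eq:data} and \eqref{eq:claim}.
\end{proof}

\subsection{Regularity along $N^-$}

Fix $L\geq\max\{3m,L(0),\dots,L(m)\}$ and a mollifier $\varphi$ of order $L+3$ on $N^-$. Put $t_*=t^{1+\eta}$.

\begin{proposition}\label{prop:max}
We have $\norm{h^0-\varphi_{t_*}h^0}_{-2}\lesssim\nu$.
\end{proposition}

Define $\varphi^0\in\cT_{L+3}$ by $\varphi^0_1=\varphi_2-\varphi_1$. By Lemma~\ref{lem:moments},
\begin{equation}\label{eq:phi0}
\varphi^0=\sum_{|J|=2}Y^J*\xi^J,\qquad\xi^J\in\cT_L.
\end{equation}
In the next proof, finitely many test functions in $\cT_L$ are derived from $\varphi$ and applied directly to $h^0$. They depend only on $\varphi$ and $m$. Let $\cK\subset\cT_L$ be a finite set that contains all of them, including the $\xi^J$. For $s\geq1$ put
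\[
E(s)=\max_{\xi\in\cK}\norm{\xi_sh^0}.
\]

\begin{lemma}\label{lem:three}
Let $B\geq2$ be a power of $2$, let $s\geq B$, and let $0\leq k\leq m$. Then
\begin{multline}\label{eq:three}
E(s)\lesssim T^b\Big(B^{-k}E(s/B)+B^{k-1-\beta}E(sB)\Big)\\
+\sum_{j\geq0}(2^jB)^{-2}E(2^jBs)+T^bB^{k+1}s\,\omega(s/B),
\end{multline}
where $b$ and the implied constant do not depend on $B$.
\end{lemma}

\begin{proof}
Let $\xi\in\cK$, $s_1=s/B$ and $s_2=sB$. The vector $v=(\varphi_{s_2}-\varphi_{s_1})h^0$ is smooth, because $h^0$ is smooth along $P$. We have
\[
\xi_sh^0=\xi_s\varphi_{s_1}h^0+\xi_s(1-\varphi_{s_2})h^0+\xi_sv.
\]
By Lemma~\ref{lem:moments}, the first term is $\lesssim B^{-L}\max_{|J|=L}\norm{(Y^J*\varphi)_{s_1}h^0}\leq B^{-k}E(s_1)$. For the second, write $1-\varphi_{s_2}=\sum_{j\geq0}\varphi^0_{2^js_2}$ and use \eqref{eq:phi0}, moving the two derivatives onto $\xi_s$. This gives the series in \eqref{eq:three}.

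For the third term, Proposition~\ref{prop:pairs} gives
\begin{equation}\label{eq:key}
\xi_sv=s^{-k}\sum_{i,j}\sum_RR\,\xi^i_s\,\psi^{ij}_R\,Y_j^kZ_jv.
\end{equation}
Fix $j$ and drop it from the notation. We split $Zv$ into three parts:
\begin{equation}\label{eq:split}
Zv=(\varphi_{s_2}-\varphi_{s_1})Zh^0-[Z,\varphi_{s_1}]h^0+[Z,\varphi_{s_2}]h^0.
\end{equation}

The first part is the sum of $\varphi^0_{s'}Zh^0$ over $s'=s_1,2s_1,\dots,s_2/2$. By Proposition~\ref{prop:cont} and \eqref{eq:intP},
\[
\norm{Y^k\varphi^0_{s'}Zh^0}_{(s')}\lesssim T^b(s')^k\omega(s').
\]
Apply \eqref{eq:K1} at scale $s'$ and sum over $s'$. The contribution to \eqref{eq:key} is $\lesssim T^bB^{k+1}s\,\omega(s_1)$.

For the other two parts, call a \emph{block at scale $s'$} a fixed linear combination of vectors $u\,\xi'_{s'}h^0$, with $u\in U(\g_0)$ and $\xi'\in\cK$. By \eqref{eq:intP}, a block has norm $\lesssim T^bE(s')+O(t^{-\infty})$. By Lemma~\ref{lem:comm}, and because $Z\in\g_1^\C$,
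\[
Y^k[Z,\varphi_{s'}]h^0=(s')^{k-1}w_{s'},
\]
where $w_{s'}$ is a block whose test functions lie in $\cT_{L+1}$. The derivatives of $w_{s'}$ that enter $\norm{w_{s'}}_{(s')}$ are again blocks. By Lemma~\ref{lem:moments}, $w_{s'}$ is also $1/s'$ times a sum of $\g_{-1}$-derivatives of blocks, and the $\g_0$-derivatives of these are blocks.

Now apply \eqref{eq:K1} at scale $s_1$ to $w_{s_1}$, and \eqref{eq:K2} with $s'=s_2$ to $w_{s_2}$. The contributions of the last two parts of \eqref{eq:split} to \eqref{eq:key} are at most a constant times
\[
s^{-k}s_1^{k-1}\cdot s_1\cdot T^bE(s_1)=T^bB^{-k}E(s_1)
\]
and
\[
s^{-k}s_2^{k-1}\cdot sB^{-\beta}\cdot T^bE(s_2)=T^bB^{k-1-\beta}E(s_2).
\]
The terms $O(t^{-\infty})$ are absorbed by the last term of \eqref{eq:three}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:max}]
Let $B$ be the least power of $2$ with $B^{\beta/4}\geq T^{b+1}$, where $b$ is the exponent in \eqref{eq:three}. Then $B$ is itself at most a constant times a power of $T$ that does not depend on $W$. In particular we may assume $B\leq t$.

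We define a weight $w(s)$ through its \emph{slope}, the derivative of $\log_Bw$ with respect to $\log_Bs$. For $s\leq t_*$ let $w(s)=(s/t_*)^{m-1}$. Beyond $t_*$, let the slope decrease from $m-1$ at the constant rate $\beta/4$ until it reaches $-1$, and then remain equal to $-1$. The transition takes place over a factor $B^{4m/\beta}$ in $s$. Therefore
\begin{equation}\label{eq:weight}
s\,w(s)\lesssim t_*\min\{T^b,(s/t_*)^m\}\ \text{ for all }s,\qquad s\,w(s)\geq t_*\ \text{ for }s\geq t_*.
\end{equation}
Both $w$ and $E$ are bounded, so $E_*=\sup_{s\geq1}w(s)E(s)$ is finite.

If $s\leq B$, the choice of $m$ gives $w(s)E(s)\lesssim t^{-\eta(m-1)}t^{2\ell+1}\leq\nu$.

Let $s\geq B$. On $[s/B,sB]$ the slope varies by at most $\beta/2$. The intervals
\[
\big[k-1-\tfrac34\beta,\ k-\tfrac14\beta\big],\qquad0\leq k\leq m,
\]
cover $[-1,m-1]$, and consecutive ones overlap in an interval of length $\beta/2$. So one of them contains all the slopes on $[s/B,sB]$. For that $k$,
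\[
w(s)B^{-k}\leq B^{-\beta/4}w(s/B),\qquad w(s)B^{k-1-\beta}\leq B^{-\beta/4}w(sB).
\]
Also $w(s)\leq(s'/s)w(s')$ for all $s'\geq s$. Multiply \eqref{eq:three} by $w(s)$ and use \eqref{eq:weight}. We obtain
\[
w(s)E(s)\lesssim T^{-1}E_*+T^bt_*\big(\nu+t^{2\ell+1}(t/t_*)^m\big)\lesssim T^{-1}E_*+T^bt_*\nu.
\]
Since $T$ is large, it follows that $E_*\lesssim T^bt_*\nu$. By \eqref{eq:weight}, $E(s)\lesssim T^b\nu s$ for $s\geq t_*$. Finally, \eqref{eq:phi0} gives
\[
\norm{h^0-\varphi_{t_*}h^0}_{-2}\lesssim\sum_{j\geq0}(2^jt_*)^{-2}E(2^jt_*)\lesssim T^bt_*^{-1}\nu\leq\nu.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:linear}}\label{sec:endlinear}

Let $T_*=T^{1+\eta}$, and let $\phi$ be a mollifier of order $p$ on the vector space $\p$. Put
\[
\Pi=\int_\p\phi(x)\pi(\exp(x/T_*))\,dx,\qquad h=\varphi_{t_*}\Pi h^0.
\]
By Taylor's formula, $\norm{h^0-\Pi h^0}\lesssim t^{2\ell+1}T^{-\eta p}$. This is $\lesssim\nu$ when $p$ is large. With Proposition~\ref{prop:max} we get
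\begin{equation}\label{eq:close}
\norm{h-h^0}_{-2}\lesssim\nu.
\end{equation}

The operator $\varphi_{t_*}\Pi$ is convolution with a smooth function on $G$ that has bounded support and $C^2$ norm $\lesssim t^c$. Apply to it an element of the scaled basis for $(T_*,t_*)$. By Lemma~\ref{lem:comm}, the result is a bounded combination of operators of the same form, with test functions in bounded sets. Therefore
\begin{equation}\label{eq:smooth}
|h|_{r;T_*,t_*}\lesssim t^c\norm{h^0}_{-2}\qquad\text{for all }r.
\end{equation}
In particular, \eqref{eq:intG} applies to $f$, to $h$ and to the vectors derived from them below. By Proposition~\ref{prop:h0} and \eqref{eq:close}, $\norm{f_\gamma-\delta_\gamma h}_{-2}\lesssim\nu$. So \eqref{eq:intG} and the Sobolev embedding give
\[
\norm{f_\gamma-\delta_\gamma h}_{C^0}\lesssim t^c\mu^{1/3}.
\]
It follows that $\norm{\delta_\gamma h}_1\lesssim t^c$. By Lemma~\ref{lem:hardy} and \eqref{eq:intG}, $\norm{Zh}_{c_0}\lesssim t^c$ for $Z\in\g_1$. Then $\norm{h}\lesssim t^c$ by \eqref{eq:poincare}, and $\norm{h^0}_{-2}\lesssim t^c$ by \eqref{eq:close}. Now \eqref{eq:smooth} gives the bound on $|h|_{r;T_*,t_*}$ for every $r$, with no further assumption on $f$. Replace $h$ by its real part. \qed

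\subsection{Proof of Theorem~\ref{thm:cocycle}}

Let $f$ be a cocycle over $\Lambda$, so that $f_{\gamma\gamma'}=f_\gamma+\pi(\gamma)f_{\gamma'}$. Its means form a homomorphism, which we subtract. We may then assume that $\norm{f}_{C^0}\leq1$ on $S$.

Apply Theorem~\ref{thm:linear} with $D=0$, $\eta=1$, $\mu=t^{-\ell}$ and $t=2,4,8,\dots$, and call the solutions $h_t$. Then $\norm{\delta_\gamma(h_{2t}-h_t)}\lesssim t^{c-\ell/3}$. As in Section~\ref{sec:endlinear}, it follows that
\[
\norm{h_{2t}-h_t}_j\lesssim t^{c+4j-\ell/3}.
\]
For any $j$, taking $\ell$ large gives a solution of $\delta_\gamma h=f_\gamma$ with $\norm{h}_j<\infty$. The solution in $\cH$ is unique by ergodicity, so it is smooth.

For $\Delta=N$, we may now assume that $f$ has zero mean and vanishes on $\Lambda$. Then $\delta_1f_\gamma=\delta_\gamma f_{\lambda_1}=0$ for all $\gamma\in N$. So $f=0$ by ergodicity. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:kam}

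We trivialize $TM$ by the vector fields in $\g$, and write $J_H:M\to\operatorname{End}\g$ for the differential of a map $H$. For $f:M\to\g$ let $\Exp(f)(x)=\exp(f(x))x$. Put
\[
(\gamma\cdot f)(x)=\Ad(\iota_D(\gamma))f(\iota_D(\gamma)^{-1}x),
\]
so that $\iota_D(\gamma)\circ\Exp(f)=\Exp(\gamma\cdot f)\circ\iota_D(\gamma)$. Until Section~\ref{sec:N} we take $\Delta=\Lambda$.

\subsection{The twisted equation}

Present $\Lambda$ by finitely many relations $w=w'$ between words in $S$, including the relations $\lambda_j\gamma=\gamma\lambda_j$. For a $\g$-valued family $f$ and a word $w=\gamma_1\cdots\gamma_p$, put $f_w=\sum_i(\gamma_1\cdots\gamma_{i-1})\cdot f_{\gamma_i}$. The \emph{defect} of $f$ is the largest of the norms $\norm{f_w-f_{w'}}_{C^0}$. Let $\theta=3^{-5}$.

\begin{proposition}\label{prop:twisted}
Let $\ell,\eta,W,t,T,\mu,D$ be as in Theorem~\ref{thm:linear}, with $W_0$ and $r_0$ enlarged if necessary. Let $f$ be a smooth $\g$-valued family with $\norm{f}_{C^0}\leq1$, with defect at most $\mu$, and with $|f|_{r_0;T,t}\leq At^\ell$. Then there are $h:M\to\g$ and $D'\in\Hom(\g_1,\g_2)$ such that $|D'|\lesssim1$ and
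\[
\norm{f_\gamma-(\gamma\cdot h-h)-D'(\gamma)}_{C^0}\lesssim t^c\mu^\theta,\qquad
|h|_{r;T^{1+\eta},t^{1+\eta}}\lesssim t^c\quad\text{for all }r.
\]
\end{proposition}

\begin{proof}
The means of the $f_\gamma$ form a constant family with defect $\lesssim\mu$. By Lemma~\ref{lem:kostant}, the constant families with zero defect are exactly those of the form $\gamma\cdot v-v+D'(\gamma)$ with $v\in\g$. They form a space whose dimension does not depend on $D$. So the linear maps involved have constant rank on the compact set $|D|\leq1$. Hence the means lie within $O(\mu)$ of such a family, with $v$ and $D'$ bounded.

It remains to treat $f$ with zero mean. The action $\Ad\iota_D(\gamma)$ is block triangular with respect to $\g_{-2},\dots,\g_2$, with identity blocks on the diagonal. So Theorem~\ref{thm:linear}, with $\eta/8$ in place of $\eta$, applies to each coordinate of the $\g_{-2}$ component of $f$. Subtract from $f$ the twisted coboundary of the solution. This does not change the defect. The new family has size $\lesssim t^c$, and its $\g_{-2}$ component is $\lesssim t^c\mu^{1/3}$.

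It follows that the $\g_{-1}$ component of the new family satisfies $\norm{\partial f}_{C^0}\lesssim t^c\mu^{1/3}$. After dividing by a constant times $t^c$, we apply Theorem~\ref{thm:linear} to it at the new scale, with $\mu^{1/3}$ in place of $\mu$. Subtracting the coboundary does not affect the lower component. After five such steps all components are $\lesssim t^c\mu^\theta$. Finally, $(1+\eta/8)^5\leq1+\eta$.
\end{proof}

\subsection{The inductive step}

Fix $\eta=\theta/8$. Consider pairs $(H,D)$, where $|D|\leq1$ and $H$ is a smooth diffeomorphism in a small fixed $C^2$ neighborhood of the identity. Define $f_\gamma$ by
\[
H^{-1}\circ\alpha(\gamma)\circ H=\Exp(f_\gamma)\circ\iota_D(\gamma),\qquad\gamma\in S,
\]
and call $\norm{f}_{C^0}$ the \emph{error} of $(H,D)$.

\begin{lemma}\label{lem:step}
There is $\ell_*$ with the following property. Let $\ell\geq\ell_*$, and let $W\geq W_0(\ell)$ and $r_0\geq4$ be as in Proposition~\ref{prop:twisted}. Suppose that $t$ is sufficiently large in terms of $\ell,W,A$, that $T=t^{1/W}$, and that
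\[
\max_{\gamma\in S}\norm{\alpha(\gamma)}_{C^{r_0}}\leq A,\qquad|J_H|_{r_0;T,t}\leq A.
\]
Suppose that $(H,D)$ has error at most $\epsilon$, where $t^{-\ell}\leq\epsilon\leq t^{-\ell_*}$. Then there is a pair $(H',D+D')$ with error at most $\epsilon^{1+2\eta}$, such that $|D'|+d_{C^0}(H,H')\lesssim t^c\epsilon$ and
\begin{equation}\label{eq:J}
|J_{H'}|_{r;T^{1+\eta},t^{1+\eta}}\leq(1+C_rt^c\epsilon)\,|J_H|_{r;T,t}\qquad\text{for all }r.
\end{equation}
Here $C_r$ depends only on $r,\ell,W$ and $A$.
\end{lemma}

\begin{proof}
The family $f$ is bounded in $C^2$, so $\norm{f}_{C^1}\lesssim\epsilon^{1/2}$. Composition of maps $\Exp(\cdot)$ corresponds to addition, up to an error bounded by the product of the $C^0$ and $C^1$ norms. Since $\alpha$ is an action, the defect of $f$ is therefore $\lesssim\epsilon^{3/2}$.

To avoid estimating high derivatives of $H^{-1}$, we replace $f$ by a nearby family. Define $F_\gamma$ and $\tilde f_\gamma$ by
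\[
\alpha(\gamma)\big(H(\iota_D(\gamma)^{-1}x)\big)=\exp(F_\gamma(x))H(x),\qquad\tilde f_\gamma=J_H^{-1}F_\gamma.
\]
The left side of the first equation is $H(\exp(f_\gamma(x))x)$. By Taylor's formula, $\norm{\tilde f-f}_{C^0}\lesssim\epsilon^2$. Moreover, $F_\gamma(x)$ is a fixed function, as smooth as $\alpha(\gamma)$, of the two points $H(\iota_D(\gamma)^{-1}x)$ and $H(x)$. Translations by $\iota_D(\gamma)$ are bounded for the scaled norms. So the chain rule gives $|\tilde f|_{r_0;T,t}\lesssim1$.

Apply Proposition~\ref{prop:twisted} with $\mu=\epsilon^{1/2}$ to $\tilde f$ divided by a constant times $\epsilon$. We get $h$ and $D'$ with $|D'|\lesssim\epsilon$ and
\[
|h|_{r;T^{1+\eta},t^{1+\eta}}\lesssim t^c\epsilon,\qquad
\norm{f_\gamma-(\gamma\cdot h-h)-D'(\gamma)}_{C^0}\lesssim t^c\epsilon^{1+\theta/2}.
\]
Let $H'=H\circ\Exp(-h)$. Since $\iota_{D+D'}(\gamma)=\exp(D'(\gamma))\iota_D(\gamma)$, the new family is
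\[
f'_\gamma=f_\gamma-(\gamma\cdot h-h)-D'(\gamma)+O(t^c\epsilon^{3/2}).
\]
Choose $\ell_*\geq8c/\theta$. Then the new error is $\lesssim\epsilon^{1+3\theta/8}$, which is at most $\epsilon^{1+2\eta}$ for large $t$.

Finally, $J_{H'}=(J_H\circ\Exp(-h))J_{\Exp(-h)}$. The matrix $J_{\Exp(-h)}-I$ is a smooth function of $h$ and its first derivatives, and it vanishes when they do. Passing to the scaled basis multiplies its entries by at most $t^4$. So, in the fixed basis and in the scaled basis, its entries have norm $|\cdot|_{r;T^{1+\eta},t^{1+\eta}}$ at most $C_rt^c\epsilon$. We may assume $t^c\epsilon\leq1$. The chain rule and the product rule now give \eqref{eq:J}.
\end{proof}

\subsection{Convergence}

Fix $\ell$ and $W$, and start from a pair that satisfies the hypotheses of Lemma~\ref{lem:step} for some $t_0$ and $\epsilon_0$. Set
\[
t_{i+1}=t_i^{1+\eta},\qquad T_i=t_i^{1/W},\qquad\epsilon_{i+1}=\max\{\epsilon_i^{1+2\eta},t_{i+1}^{-\ell}\}.
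\]
Then $t_i^{-\ell}\leq\epsilon_i\leq t_i^{-\ell_*}$ for all $i$, and $\epsilon_i=t_i^{-\ell}$ for large $i$. We may assume $\ell_*\geq c+18$.

Apply the lemma repeatedly, with $2A$ in place of $A$. If $t_0$ is large, then $\sum_it_i^c\epsilon_i$ is small, and \eqref{eq:J} keeps $|J_{H_i}|_{r_0;T_i,t_i}$ below $2A$. It also shows that $|J_{H_i}|_{r;T_i,t_i}$ is bounded in $i$ for every $r$. In particular $\norm{H_i}_{C^{2j}}\lesssim t_i^{4j}$, and interpolation gives
\begin{equation}\label{eq:cauchy}
d_{C^j}(H_i,H_{i+1})\lesssim t_i^{c/2+4j}\epsilon_i^{1/2}.
\end{equation}
For $j=2$, the constant depends only on $\ell,W,A$, and the right side is at most $t_i^{-1}$. So the total change of $H_i$ in $C^2$, and of $D_i$, tends to zero as $t_0\to\infty$. Thus the iteration continues indefinitely. Its limit $(H,D)$ has error zero, and $H$ is of class $C^j$ whenever $\ell>c+8j$.

Now let $\ell=2\ell_*$, $W=W_0(2\ell_*)$ and $r=r_0$. If $\alpha$ is sufficiently $C^r$ close to the standard action, we can start from $(\mathrm{id},0)$ with $t_0$ as large as we wish. This gives a conjugacy $(H,D)$, with $H$ close to the identity in $C^2$ and $D$ small. It remains to show that $H$ is smooth.

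We first show that for every $j$ there is some conjugacy of class $C^j$. At a late step of the iteration we have $\epsilon_i=t_i^{-2\ell_*}$. Replace $(t_i,W)$ by $(t_i^2,2W)$. This leaves $T_i$ unchanged and does not increase the scaled norms, and now $\epsilon_i=(t_i^2)^{-\ell_*}$. The value of $r_0$ may increase. But $\alpha$ is smooth, and the norms of $J_{H_i}$ of every order are bounded in $i$. So if $i$ is large enough, we can restart the iteration from $(H_i,D_i)$ with the new parameters. Given any $\ell$, finitely many such doublings give $W\geq W_0(\ell)$. We then restart once more with this $\ell$. For $\ell>c+8j$, the limit is a conjugacy $(H^{(j)},D^{(j)})$ of class $C^j$.

\begin{lemma}\label{lem:const}
Let $u$ be a unipotent endomorphism of a finite dimensional space $V$. Every continuous map $F:M\to V$ with $F(\lambda_1x)=uF(x)$ is constant.
\end{lemma}

\begin{proof}
The sequence $F(\lambda_1^ix)=u^iF(x)$ is a bounded polynomial in $i$, hence constant. So $F$ is invariant under $\lambda_1$, which acts ergodically by \eqref{eq:decay}.
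\end{proof}

Every $\iota_D$ fixes $\lambda_1$. So $\Phi=H^{-1}\circ H^{(j)}$ commutes with $\lambda_1$, and
\[
J_\Phi(\lambda_1x)=\Ad(\lambda_1)J_\Phi(x)\Ad(\lambda_1)^{-1}.
\]
By Lemma~\ref{lem:const}, $J_\Phi$ is constant. Hence $\Phi(\exp(v)x)=\exp(J_\Phi v)\Phi(x)$ for all $v\in\g$, and $\Phi$ is smooth. Thus $H=H^{(j)}\circ\Phi^{-1}$ is of class $C^j$ for every $j$. This proves Theorem~\ref{thm:main} for lattices.

\subsection{The action of $N$}\label{sec:N}

Let $\alpha$ be a small perturbation of the standard action of $N$. Fix a lattice $\Lambda\subset N$, and let $(H,D)$ be the conjugacy for $\alpha|_\Lambda$. The generating vector fields of $H^{-1}\alpha H$ are invariant under the central element $\lambda_1$. By Lemma~\ref{lem:const} they are constant. So they are given by a linear map $\jmath:\n\to\g$, which is close to the inclusion.

Let $\gamma\in S$ and $Z=\log\gamma$. The elements $\exp(\jmath Z)$ and $\iota_D(\gamma)$ are close and act in the same way on $M$. The kernel of the action of $G$ is finite, so they are equal. Since $\exp$ is a local diffeomorphism at the nilpotent element $Z$, we get $\jmath Z=\log\iota_D(\gamma)$. These vectors $Z$ span $\n$. Hence $H^{-1}\alpha H$ is the action by translations through $\iota_D$. \qed

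\section{Proof of Theorem~\ref{thm:flex}}\label{sect:flex}\label{sec:flex}

We deform $\Gamma$ by a homomorphism into the centralizer of $N$, in the manner of Goldman \cite{Go}. Let $\lambda=\exp Z\neq e$ be an element of $\Delta$ that is central in $N$. Let $\chi:\Gamma\to\R$ be a nonzero homomorphism, and choose a smooth function $F:G\to\R$ with $F(g\gamma)=F(g)+\chi(\gamma)$ for $\gamma\in\Gamma$. The differential of $F$ descends to $M$, so $F$ is Lipschitz for a right invariant metric.

For small $\epsilon>0$, the map $\Phi(g)=\exp(\epsilon F(g)Z)g$ is a diffeomorphism of $G$, with
\[
J_\Phi(g)v=\Ad(\exp(\epsilon F(g)Z))\big(v+\epsilon\,dF(v)Z\big).
\]
Since $Z$ is central in $\n$, the action $\alpha_\epsilon(y)=\Phi^{-1}\circ y\circ\Phi$ of $N$ commutes with $\Gamma$ and descends to $M$. It is generated by the vector fields
\[
Y-\frac{\epsilon\,dF(Y)}{1+\epsilon\,dF(Z)}Z,\qquad Y\in\n.
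\]
So it converges to the standard action in $C^\infty$ as $\epsilon\to0$.

Suppose that $\alpha_\epsilon(\lambda)\circ H=H\circ g_*$ for a $C^1$ diffeomorphism $H$ of $M$ and an element $g_*\in G$. For $g\in G$ put
\[
\mathcal J(g)=J_\Phi(g)J_H(H^{-1}(g\Gamma)),\qquad g_j=\alpha_\epsilon(\lambda)^jg.
\]
The chain rule gives
\begin{equation}\label{eq:exppoly}
\mathcal J(g_j)=\Ad(\lambda)^j\,\mathcal J(g)\,\Ad(g_*)^{-j},\qquad j\in\Z.
\end{equation}
Since $(\ad Z)^2\neq0$ and $(\ad Z)^3=0$, we have $\norm{\mathcal J(g)}\asymp1+F(g)^2$.

Now $g_j=\exp(s_jZ)g$, where $s_0=0$ and the differences $s_{j+1}-s_j$ lie in $[\frac12,2]$. The distance from $\exp(sZ)$ to the identity is $O(\log(2+|s|))$. Hence $\norm{\mathcal J(g_j)}=O(\log^2(2+|j|))$. By \eqref{eq:exppoly}, the sequence $\mathcal J(g_j)$ lies in a fixed finite dimensional space of exponential polynomials in $j$. An exponential polynomial that is $o(|j|)$ on $\Z$ is bounded. On the finite dimensional space of the bounded ones, the supremum is controlled by finitely many values. So $F(g_j)$ is bounded, uniformly for $g$ in a compact set.

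It follows that $F(\exp(sZ)g)-F(g)$ is bounded on $\R\times G$. Let $K$ be a maximal compact subgroup. Then $F(kg)-F(g)$ is bounded on $K\times G$, and $G=K\exp(\R Z)K$ because $G$ has rank one. So $F$ is bounded, which contradicts $\chi\neq0$. \qed

\appendix
\section{Unitary representations of $\Sp(n,1)$ and $F_4^{-20}$}\label{app}

We have $G_0=K_0\times\exp(\R X)$, where $K_0$ is compact and connected. The following data are standard. Here $\rho=\frac12\dim\g_1+\dim\g_2$.
\[
\begin{array}{c|c|c|c|c}
G&\mathfrak k_0&\g_{\pm1}^\C&\g_{\pm2}&\rho\\ \hline
\Sp(n,1)&\mathfrak{sp}(1)\oplus\mathfrak{sp}(n-1)&\C^2\otimes\C^{2n-2}&\R^3&2n+1\\
F_4^{-20}&\mathfrak{so}(7)&\text{spin module }\C^8&\R^7&11
\end{array}
\]

\begin{lemma}\label{lem:structure}
The group $K_0$ is irreducible on $\g_{\pm1}^\C$ and transitive on the spheres of $\g_2$. We have $[Z,\g_1]=\g_2$ for every nonzero $Z\in\g_1$. There are nonzero $Y\in\g_{-1}^\C$ and $Z\in\g_1^\C$ with $[Y,Z]=0$.
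\end{lemma}

\begin{proof}
The first two sentences are classical. Let $Y$ and $Z$ be highest weight vectors for $K_0$. They have the same weight $\varpi\neq0$, so $[Y,Z]\in\g_0^\C$ has weight $2\varpi$. But $2\varpi$ is not a root of $\mathfrak k_0$. In the first case it is nonzero on both simple factors, and in the second it is $(1,1,1)$.
\end{proof}

\begin{lemma}\label{lem:kostant}
For every lattice $\Lambda'\subset N$, restriction identifies the continuous cocycles $N\to\g$ with the cocycles $\Lambda'\to\g$, for the adjoint action. Every such cocycle has the form $\gamma\mapsto\Ad(\gamma)v-v+D(\gamma)$, with $v\in\g$ and $D\in\Hom(\g_1,\g_2)$.
\end{lemma}

\begin{proof}
A cocycle on $\Lambda'$ is a homomorphic section into the simply connected nilpotent group $N\ltimes\g$. It extends uniquely to $N$ by Malcev's theorem. So it suffices to compute $H^1(\n,\g)$.

The complexification of $\p$ is the maximal parabolic subalgebra defined by the simple root $\alpha=\alpha_2$ of $C_{n+1}$, or $\alpha=\alpha_4$ of $F_4$. Let $\tilde\alpha$ be the highest root. By Kostant's theorem \cite{Ko1}, $H^1(\n_\C,\g_\C)$ is an irreducible $\g_0$-module with highest weight $s_\alpha(\tilde\alpha)-\alpha$. In both cases $\tilde\alpha$ is orthogonal to $\alpha$. So $X$ acts on $H^1$ by $\tilde\alpha(X)-\alpha(X)=1$. The $1$-cochains on which $X$ acts by $1$ are exactly the elements of $\Hom(\g_1,\g_2)$, and all of them are cocycles.
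\end{proof}

\begin{proposition}\label{prop:mix}
There are $\kappa>1$ and $c_0$ such that, for $s\geq0$ and smooth $v,w\in\cH$,
\begin{equation}\label{eq:decay}
|\langle\pi(a_s)v,w\rangle|\lesssim e^{-\kappa s}\norm{v}_{c_0}\norm{w}_{c_0}.
\end{equation}
Moreover, $\norm{v}_{c_0}\norm{w}_{c_0}$ may be replaced by $\norm{v}_{N,c_0}\norm{w}_{P^-,c_0}$ or by $\norm{v}_{P,c_0}\norm{w}_{N^-,c_0}$. The estimates then hold whenever these norms are finite.
\end{proposition}

\begin{proof}
A unitary representation is strongly $L^p$ if its matrix coefficients lie in $L^p(G)$ for a dense subspace of vectors. We first check that there is an integer $q<\rho$ such that every nontrivial irreducible unitary representation $\sigma$ of $G$ is strongly $L^{2q}$.

For $\Sp(n,1)$, Li \cite{Li} proved that $\sigma$ is strongly $L^p$ for every $p>2n+1$; see also \cite[Section~1]{LS}. So $q=n+1$ will do.

For $F_4^{-20}$, let $K$ be a maximal compact subgroup, and let $(e_i)$ be an orthonormal basis of a $K$-type of $\sigma$. Then $\sum_{i,j}|\langle\sigma(g)e_i,e_j\rangle|^2$ is a coefficient of a $K$-invariant vector of $\sigma\otimes\bar\sigma$, which has no $G$-invariant vectors. It is therefore an integral of nontrivial positive definite spherical functions. By Kostant \cite{Ko2}, their parameters lie in $i\R\cup[-5,5]$, so they are uniformly $O(e^{-6s})$ at $a_s$. Haar measure grows like $e^{22s}$, so $q=4$ will do.

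By Cowling, Haagerup and Howe \cite{CHH}, the $K$-finite vectors of a strongly $L^{2q}$ representation satisfy
\[
|\langle\sigma(g)v,w\rangle|\leq(\dim\langle Kv\rangle\dim\langle Kw\rangle)^{1/2}\norm{v}\norm{w}\,\Xi(g)^{1/q},
\]
where $\Xi(a_s)\lesssim(1+s)e^{-\rho s}$ is the Harish-Chandra function. Summing over $K$-types and over the irreducible components of $\cH$ gives \eqref{eq:decay} for any $\kappa\in(1,\rho/q)$.

For the refinement, we move derivatives from one vector to the other. On any Lie group and for any $l$, the Dirac mass is a finite sum $\sum\vartheta_i*u_i$, with $\vartheta_i\in C_c^l$ and $u_i$ in the enveloping algebra. This follows by truncating a local fundamental solution of a high power of the Laplacian. Apply it to $N^-$ or $G_0$, and conjugate by $a_s$. We get
\[
\langle\pi(a_s)v,w\rangle=\sum_i\big\langle\pi(a_s)\pi(\vartheta_i)^*v,(\Ad(a_s)u_i)w\big\rangle,
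\]
and the elements $\Ad(a_s)u_i$ are bounded for $s\geq0$. Thus $v$ is smoothed along that subgroup, at the cost of derivatives of $w$ along it. Symmetrically, $w$ may be smoothed along $N$ or $G_0$, at the cost of derivatives of $v$.

Start from \eqref{eq:decay} and increase the order of the norms at each step. Smoothing $v$ along $N^-$ replaces its norm by a $P$-norm. Smoothing $w$ along $N$ then replaces its norm by a $P^-$-norm. Finally, smoothing either vector along $G_0$ gives the two stated estimates.
\end{proof}

\end{document}
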